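# Rotation Synchronization on the Square Lattice Has a Finite Correlation Length at Every Noise Level

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies how far attitude information can travel through a planar network of noisy relative measurements. The unknowns lie in a compact connected semisimple group, such as $SO(3)$, and are attached to the vertices of $\mathbb Z^2$. The noise is an isotropic matrix Gaussian of precision $\beta$, either in the ambient space or restricted to the group. For every $\beta<\infty$, the Bayesian posterior is shown to forget distant attitudes exponentially fast, with a correlation length of at most $e^{C(1+\beta)}$. This establishes the counterpart, on the Nishimori line, of Polyakov's prediction for two-dimensional models with non-abelian symmetry. In both noise models the log-likelihoods are linear in the data and remain so under changes of frame, and the second derivative along a change of frame contains the score of a commutator. This forces a loss of Fisher information at every length scale. A percolation argument then turns small Fisher information into exponential decay.

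## 1 Introduction

Recovering attitudes from noisy relative measurements is a basic step in structure from motion, pose graph optimization and network calibration [2–4]. When only neighbouring bodies can be compared, errors accumulate, and one wants to know over what distance a relative attitude can still be estimated. The standard test case places an unknown element $\theta_u$ of a compact group $G$ at each vertex of $\mathbb Z^d$, and a noisy copy of $\theta_u^{-1}\theta_v$ on each edge.

Existing results come from two directions. Cramér–Rao bounds relate the error to the effective resistance of the measurement graph [5], which grows logarithmically in the plane. Bayesian analyses ask whether distant relative attitudes can be estimated better than by guessing. The closest work is that of Abbe, Massoulié, Montanari, Sly and Srivastava [6]. They proved that this is possible at low noise when $d\ge3$, and for certain finite groups when $d=2$. They also proved that it is impossible for some continuous groups when $d=2$. Information percolation [7, 8] gives exponential decay of correlations in any dimension, but only at high noise.

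The posterior of this problem is a disordered spin system on the Nishimori line [9], for which Garban and Spencer [10] established continuous symmetry breaking when $d\ge3$. In the plane, arguments of Mermin–Wagner type [11, 12] yield power-law bounds. They use a single one-parameter subgroup and therefore treat $SO(2)$ and $SO(3)$ alike. Polyakov [13] predicted a sharp difference for planar ferromagnets: non-abelian symmetry should produce exponential decay at every positive temperature, with a correlation length exponential in the inverse temperature. To our knowledge, the corresponding statement for the estimation problem has not been proved at low noise for any continuous non-abelian group.

Our restricted noise model parallels the construction of Wang, Gui and Zhong [1], which builds on Downs [14]. They restrict an ambient matrix Gaussian to a motion group. Orthogonality makes the term quadratic in the attitude constant, so Bayesian updates reduce to algebra on the coefficients of a few fixed statistics. In [1] this conjugacy is used to filter a single pose. Here the constant quadratic term lets us write the ambient and restricted noise models in one log-linear form. The paper makes three contributions.

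First, Section 3 computes the first two derivatives of the likelihood along a change of frames and transfers them to blocks whose interior attitudes have been integrated out. The resulting estimates are uniform in the block size.

Second, Section 4 shows that the Fisher information of a block about a twist of its boundary decreases by a definite amount per length scale. It starts at order $\beta$ and becomes small by scale $e^{C(1+\beta)}$. The argument is a nonperturbative form of the one-loop mechanism in [13]. It borrows the missing information principle from statistics [15] and the use of an additivity defect from homogenization [16].

Third, Section 5 proves the main result, Theorem 5.1. Suppose that all measurements are given, together with the true attitudes at distance at least $r$ from the origin. Then the expected total variation distance from the posterior of $\theta_0$ to Haar measure is at most
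$$C\exp\big(-r\,e^{-C(1+\beta)}\big).$$
The last step uses the erasure idea of [7, 8] at the level of blocks. No result on the ferromagnet without disorder is used or claimed.

## 2 Preliminaries

### 2.1 Notation and Basic Facts

Throughout, $G\subset O(n)$ is a nontrivial compact connected Lie group with semisimple Lie algebra $\mathfrak g$. Thus $\mathfrak g$ consists of skew-symmetric matrices and is spanned by commutators. Examples are $SO(n)$ for $n\ge3$, and $SU(k)$ for $k\ge2$ written with real matrices. The universal cover $\mathrm{pr}:\tilde G\to G$ has finitely many sheets [17].

The Frobenius norm is $|\cdot|$, the $L^p$ norm of a random variable is $\|\cdot\|_p$, and total variation distance is $d_{TV}$. Positive constants $c,C$ depend only on $G\subset O(n)$, unless a subscript shows more, and may change from line to line. For $\beta>0$ we put
$$R=\lceil\beta\rceil+2 .$$

The following standard fact is proved in Appendix A.

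**Proposition 2.1.** *There are an element $h\in G$ of finite order and an integer $n_0\geq 1$ such that every element of $G$ is a product of at most $n_0$ conjugates of $h^{\pm1}$.*

### 2.2 Matrix Gaussian and Matrix Fisher Noise

The Gaussian on $\mathbb R^{n\times n}$ with mean $I$ and precision $\beta$ has density proportional to
$$e^{-\beta|W-I|^2/2}\ \propto\ e^{\beta\operatorname{tr}W}\,e^{-\beta|W|^2/2}.$$
On $G$ the last factor is constant, and the restriction is the isotropic matrix Fisher distribution [1, 14]. Both noise models therefore have a density
$$q(W)\propto e^{\beta\operatorname{tr}W}\tag{1}$$
with respect to a measure $\nu$ that is invariant under $W\mapsto gWg'$ for $g,g'\in G$. In the restricted model $\nu$ is Haar measure. In the ambient model it is the centered Gaussian of precision $\beta$. All statements below hold for both models. In both,
$$\|\mathbb EW\|_{op}\le1,\qquad \big\|\beta|W|\big\|_4\le CR .\tag{2}$$

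**Proposition 2.2.** *Let $W_e$ be finitely many independent matrices with density $q$, let $D_e\in\mathfrak g$, and put $S=\beta\sum_e\operatorname{tr}(D_eW_e)$. Then*
$$\mathbb ES=0,\qquad \mathbb ES^2\le\beta\sum_e|D_e|^2,\qquad \|S\|_4\le CR\Big(\sum_e|D_e|^2\Big)^{1/2}.$$

*Proof.* Differentiate $\int q(e^{tD}W)\,d\nu=1$ twice at $t=0$. This gives $\mathbb E\operatorname{tr}(DW)=0$ and
$$\beta^2\,\mathbb E\big(\operatorname{tr}DW\big)^2=-\beta\operatorname{tr}(D^2\,\mathbb EW)\le\beta|D|^2 .$$
The first two claims follow by independence. Independent centered variables satisfy $\mathbb E(\sum x_e)^4\le3(\sum\|x_e\|_4^2)^2$, which together with (2) gives the third. ∎

## 3 Conjugate Likelihoods on the Square Lattice

### 3.1 Definitions

An edge of $\mathbb Z^2$ is written $e=(u,v)$, where $v-u$ is the unit vector in direction $i(e)\in\{1,2\}$. On a finite edge set, let $W=(W_e)$ be independent noise matrices. Their joint density with respect to the product measure, again denoted by $\nu$, is $p(W)=\prod_eq(W_e)$. In Sections 3 and 4, $\mathbb E$ refers to this law.

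**Definition 3.1.** A field $g=(g_u)$ with values in $G$ acts by the *change of frames*
$$(g\cdot W)_e=g_uW_eg_v^{-1}.$$
For a field $f=(f_u)$ with values in $\mathfrak g$, put $X_fF(W)=\frac{d}{dt}F(e^{tf}\cdot W)\big|_{t=0}$.

This is a left action and it preserves $\nu$. Given attitudes $\theta$, the measurements are $Y=\theta^{-1}\cdot W$, so their density is $p(\theta\cdot Y)$.

**Definition 3.2.** For a finite vertex set $H$, let
$$\Pi_HF(W)=\int F(\kappa\cdot W)\,d\kappa,$$
where $\kappa$ has independent Haar entries on $H$ and equals $I$ elsewhere. The *marginal likelihood* is $Z_H=\Pi_Hp$. Let $\mathcal F_H$ be the $\sigma$-field of events invariant under all such $\kappa$.

**Definition 3.3.** The *block* $B$ of side $\ell$ with corner $z$ consists of the $2\ell^2$ edges $(u,v)$ with $u\in z+\{0,\dots,\ell-1\}^2$. Its interior is $z+\{1,\dots,\ell-1\}^2$. We write $p_B$ for the density on these edges, and $Z_B,\mathcal F_B$ for the objects above with $H$ the interior of $B$.

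An interior vertex of a block meets only edges of that block.

### 3.2 Conjugacy

The form (1) keeps the log-likelihood linear in $W$ under every change of frames.

**Theorem 3.1.** *For every field $g$,*
$$p(g\cdot W)\propto\exp\Big(\beta\sum_e\operatorname{tr}(g_v^{-1}g_uW_e)\Big),$$
*with a proportionality constant independent of $g$. With $D_e=f_u-f_v$,*
$$\frac{X_fp}{p}=S_f:=\beta\sum_e\operatorname{tr}(D_eW_e),\tag{3}$$
$$\frac{X_f^2p}{p}=S_f^2+\beta\sum_e\operatorname{tr}\big([D_e,f_u]W_e\big)+\beta\sum_e\operatorname{tr}(D_e^2W_e).\tag{4}$$

*Proof.* The first claim follows from (1) and cyclicity of the trace. Since $X_fW_e=f_uW_e-W_ef_v$, we obtain (3) and
$$X_f\operatorname{tr}(D_eW_e)=\operatorname{tr}\big((D_ef_u-f_vD_e)W_e\big).$$
Substituting $f_v=f_u-D_e$ in $X_f^2p/p=S_f^2+X_fS_f$ gives (4). ∎

The middle term of (4) is again a score, with commutators as coefficients. It is absent for abelian groups. The next result carries (3) and (4) through marginalization.

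**Proposition 3.1.** *The following hold.*

*(a) $\mathbb E[F\mid\mathcal F_H]=\Pi_H(Fp)/Z_H$ for integrable $F$.*

*(b) For $a=1,2$,*
$$X_f^aZ_H/Z_H=\mathbb E[X_f^ap/p\mid\mathcal F_H].$$
*This variable is centered, and it is identically zero if $f$ is supported in $H$.*

*(c) $Z_H(g\cdot W)$ does not depend on the values of $g$ on $H$. It is unchanged when $g$ is multiplied on the left by a constant element of $G$.*

*Proof.* Under $\nu$, the operator $\Pi_H$ is the conditional expectation given $\mathcal F_H$, so (a) is Bayes' formula.

Conjugation by a field $g$ preserves the law of $\kappa$. Hence $\Pi_H$ commutes with every change of frames, and so with $X_f$. Together with (a), this gives the identity in (b). Centering follows by differentiating $\int p(e^{tf}\cdot W)\,d\nu=1$.

The last claim in (b) and the first claim in (c) follow from the invariance of $Z_H$ under fields supported in $H$. Finally, a constant field leaves $p$ unchanged, and therefore leaves $\Pi_Hp$ unchanged. ∎

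### 3.3 Block Scores and Their Moments

**Definition 3.4.** For a block $B$ of side $\ell$ and $A=(A_1,A_2)\in\mathfrak g^2$, let
$$S_B[A]=-\frac\beta\ell\sum_{e\in B}\operatorname{tr}(A_{i(e)}W_e),\qquad T_B[A]=\mathbb E\big[S_B[A]\mid\mathcal F_B\big],$$
$$J_\ell(A,A')=\mathbb E\,T_B[A]\,T_B[A'] .$$

Here $S_B[A]$ is the score (3) of the linear field $f_u=(u_1A_1+u_2A_2)/\ell$. Thus $J_\ell$ is the Fisher information about a linear twist of the boundary when the interior attitudes are unknown. It is a positive semidefinite form that does not depend on the position of $B$. By Proposition 2.2,
$$J_\ell(A,A)\le\beta|A|^2 .\tag{5}$$

Now let $B$ have corner $0$ and side $L=m\ell$. Divide it into $m^2$ blocks $b$ of side $\ell$, with corners $Lx_b$, where $x_b\in[0,1]^2$. Let $H$ be the union of their interiors. Then
$$Z_H=\prod_bZ_b,\qquad \mathcal F_B\subset\mathcal F_H .$$
Variables attached to different small blocks are independent. For a variable attached to $b$, conditioning on $\mathcal F_H$ is the same as conditioning on $\mathcal F_b$.

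A smooth map $f:[0,1]^2\to\mathfrak g$ defines the field $f_u=f(u/L)$. Write $\nabla f=(\partial_1f,\partial_2f)$ and $[\nabla f,f]=([\partial_1f,f],[\partial_2f,f])$, and set
$$T_{b,f}=\frac{X_fZ_b}{Z_b},\qquad Q_{b,f}=\frac{X_f^2Z_b}{Z_b},\qquad T_f=\sum_bT_{b,f}.$$

**Proposition 3.2.** *Let $f,f'$ have $C^2$ norms at most $M\ge1$. Uniformly in $\ell$ and $m$,*
$$\Big\|T_{b,f}-\tfrac1mT_b\big[\nabla f(x_b)\big]\Big\|_2\le\frac{CRM}{m^2},\tag{6}$$
$$\Big\|Q_{b,f}-\tfrac1mT_b\big[[\nabla f,f](x_b)\big]\Big\|_2\le\frac{CR^2M^2}{m^2},\tag{7}$$
$$\Big|\mathbb E\,T_fT_{f'}-\int_{[0,1]^2}J_\ell(\nabla f,\nabla f')\,dx\Big|\le\frac{CR^2M^2}{m}.\tag{8}$$

*Proof.* For an edge $e=(u,v)$ of $b$ in direction $i$, Taylor's formula gives
$$D_e=-\frac{\partial_if(x_b)}{L}+O\Big(\frac{M}{mL}\Big),\qquad
[D_e,f_u]=-\frac{[\partial_if,f](x_b)}{L}+O\Big(\frac{M^2}{mL}\Big).$$
All terms lie in $\mathfrak g$. The block $b$ has $2\ell^2$ edges, and $\ell/L=1/m$.

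Apply (3) and (4) on $b$. Proposition 2.2 gives
$$\big\|S_f-\tfrac1mS_b[\nabla f(x_b)]\big\|_2\le CRM/m^2,\qquad\|S_f\|_4\le CRM/m .$$
It also shows that the middle term of (4) differs from $\frac1mS_b[[\nabla f,f](x_b)]$ by at most $CRM^2/m^2$ in $L^2$. The first term of (4) has $L^2$ norm at most $CR^2M^2/m^2$. By (2), the last term has $L^2$ norm at most $CR\sum_e|D_e|^2\le CRM^2/m^2$. Conditioning on $\mathcal F_b$ contracts $L^2$, so Proposition 3.1(b) yields (6) and (7).

By independence and centering, $\mathbb ET_fT_{f'}=\sum_b\mathbb ET_{b,f}T_{b,f'}$. By (6), each summand equals
$$m^{-2}J_\ell(\nabla f(x_b),\nabla f'(x_b))+O(R^2M^2/m^3).$$
By (5), the resulting Riemann sum is within $CRM^2/m$ of the integral. This proves (8). ∎

**Remark 3.1.** Dimension two enters here. The sum $\sum_e|D_e|^2$ for a fixed smooth profile stays bounded as $L$ grows, which makes the estimates uniform in $\ell$.

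## 4 Loss of Fisher Information

### 4.1 Decrease Across Scales

Choose pairs $U,V\in\mathfrak g$ whose commutators form a basis of $\mathfrak g$. Let $\mathcal A$ be the basis of $\mathfrak g^2$ formed by the corresponding elements $([U,V],0)$ and $(0,[U,V])$. Define
$$j(\ell)=\sum_{A\in\mathcal A}J_\ell(A,A),\qquad K=\sum_{k\le R,\ k\text{ odd}}\frac1k .$$
Then $K\ge1$ and $c\log R\le K\le C\log R$. Positive semidefiniteness and (5) give
$$J_\ell(A,A)\le Cj(\ell)|A|^2\quad(A\in\mathfrak g^2),\qquad j(\ell)\le CR .\tag{9}$$

**Proposition 4.1.** *Let $L=m\ell$ and $T=\frac1m\sum_bT_b[A]$. Then*
$$J_\ell(A,A)-J_L(A,A)=\big\|T-T_B[A]\big\|_2^2\ge0 .$$

*Proof.* Independence gives $\mathbb ET^2=J_\ell(A,A)$. Since $\frac1m\sum_bS_b[A]=S_B[A]$, we have $T=\mathbb E[S_B[A]\mid\mathcal F_H]$. Hence $T_B[A]=\mathbb E[T\mid\mathcal F_B]$, and the claim is Pythagoras' theorem. ∎

To bound this defect from below, we construct a variable that is correlated with $T$ but has zero conditional mean given $\mathcal F_B$.

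**Theorem 4.1.** *There is $c>0$ with the following property. For each $\varepsilon\in(0,1)$ there is $C_\varepsilon$ such that, if $m\ge C_\varepsilon R^7$ and $j(\ell)\ge\varepsilon$, then*
$$j(m\ell)\le j(\ell)-c\min\{j(\ell),K\}.$$

*Proof.* Write $j=j(\ell)$. Choose $A\in\mathcal A$ with $\alpha:=J_\ell(A,A)\ge j/(2\dim\mathfrak g)$. We treat $A=([U,V],0)$. The other case follows by exchanging the two coordinates. Let $T$ be as in Proposition 4.1.

*Step 1: test fields.* Let $k=(k_1,k_2)$ range over the integer pairs with $k_1$ odd and $1\le k_2\le k_1\le R$. Put
$$\varphi_k=\sin(\pi k_1x_1)\sin(\pi k_2x_2),\qquad\psi_k=\sin(\pi(k_1+1)x_1)\sin(\pi k_2x_2),$$
$$f_k=\varphi_kU+\psi_kV,\qquad c_k=k_1^{-3}.$$
The $C^2$ norms of the $f_k$ are at most $CR^2$, and
$$\sum_kc_k\le2,\qquad\sum_kc_kk_1=\sum_kc_k^2k_1^4=K .\tag{10}$$
The functions $\varphi_k$ and $\psi_k$ have the same factor in $x_2$, so $[\partial_2f_k,f_k]=0$. Consequently,
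$$\sum_kc_k[\nabla f_k,f_k]=w(x)A,\qquad w=\sum_kc_k(\psi_k\partial_1\varphi_k-\varphi_k\partial_1\psi_k).$$
Direct integration gives
$$\int_{[0,1]^2}(\psi_k\partial_1\varphi_k-\varphi_k\partial_1\psi_k)\,dx=k_1\frac{2k_1+2}{2k_1+1}\ge k_1 .$$
Therefore
$$\int w\ge K,\qquad|w|\le3\pi K,\qquad|\nabla w|\le CR .\tag{11}$$

*Step 2: a variable with zero conditional mean.* Define
$$Q=\sum_kc_k\frac{X_{f_k}^2Z_H}{Z_H}.$$
Each $f_k$ vanishes on the boundary of the unit square, so its field is supported in the interior of $B$. Proposition 3.1(b) and the tower property give
$$\mathbb E[Q\mid\mathcal F_B]=\sum_kc_k\frac{X_{f_k}^2Z_B}{Z_B}=0 .$$
Hence $\mathbb E\,T_B[A]Q=0$. By Proposition 4.1 and the Cauchy–Schwarz inequality,
$$(\mathbb E\,TQ)^2\le\big(J_\ell(A,A)-J_L(A,A)\big)\,\|Q\|_2^2 .\tag{12}$$

Since $Z_H=\prod_bZ_b$, we can write $Q=Q_1+Q_2$, where
$$Q_1=\sum_b\sum_kc_kQ_{b,f_k},\qquad Q_2=\sum_kc_k\sum_{b\ne b'}T_{b,f_k}T_{b',f_k}.$$

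*Step 3: the single-block part.* By (7) and (10),
$$Q_1=\frac1m\sum_bw(x_b)T_b[A]+\sum_b\rho_b,$$
where the $\rho_b$ are independent and centered, with $\|\rho_b\|_2\le CR^6/m^2$. Thus $\|\sum_b\rho_b\|_2\le CR^6/m$.

Independence and centering also give $\mathbb E\,TQ_2=0$. Using (11) and $\alpha\le CR$, we obtain
$$\mathbb E\,TQ\ge\frac{\alpha}{m^2}\sum_bw(x_b)-\frac{C\sqrt\alpha R^6}{m}\ge\alpha K-\frac{CR^7}{m},\tag{13}$$
$$\|Q_1\|_2\le3\pi K\sqrt\alpha+\frac{CR^6}{m}.\tag{14}$$

*Step 4: the two-block part.* Put $N^b_{kk'}=\mathbb E\,T_{b,f_k}T_{b,f_{k'}}$. By independence,
$$\mathbb EQ_2^2=2\sum_{k,k'}c_kc_{k'}\sum_{b\ne b'}N^b_{kk'}N^{b'}_{kk'}\le2\sum_{k,k'}c_kc_{k'}\big(\mathbb E\,T_{f_k}T_{f_{k'}}\big)^2 .$$
Let
$$N_{kk'}=\int J_\ell(\nabla f_k,\nabla f_{k'}),\qquad N^0_{kk'}=\int\langle\nabla f_k,\nabla f_{k'}\rangle .$$
By (8), $\mathbb E\,T_{f_k}T_{f_{k'}}=N_{kk'}+O(R^6/m)$. By (9), $0\preceq N\preceq CjN^0$.

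The functions $\varphi_k,\psi_k$ are distinct Dirichlet eigenfunctions of the square. So $N^0$ is diagonal, and $N^0_{kk}\le Ck_1^2$. Multiply the matrix inequality on both sides by $\operatorname{diag}(\sqrt{c_k})$. The Frobenius norm is monotone on positive semidefinite matrices, so
$$\sum_{k,k'}c_kc_{k'}N_{kk'}^2\le Cj^2\sum_kc_k^2k_1^4=Cj^2K .$$
It follows that
$$\|Q_2\|_2\le Cj\sqrt K+CR^6/m .\tag{15}$$

*Step 5: conclusion.* Recall that $K\ge1$ and $j\ge\alpha\ge cj\ge c\varepsilon$. If $C_\varepsilon$ is large enough, (13)–(15) give
$$\mathbb E\,TQ\ge\alpha K/2,\qquad\|Q\|_2^2\le C(jK^2+j^2K).$$
Then (12) yields
$$J_\ell(A,A)-J_L(A,A)\ge c\,\frac{jK}{j+K}\ge\frac c2\min\{j,K\}.$$
By Proposition 4.1, the other terms of $j$ do not increase. ∎

**Corollary 4.1.** *For every $\varepsilon\in(0,1)$ there are integers $\ell,m\ge1$ such that*
$$j(\ell)<\varepsilon,\qquad R^2/m\le\varepsilon,\qquad m\ell\le e^{C_\varepsilon R}.$$

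*Proof.* Take $m=\lceil C_\varepsilon R^7\rceil$, with $C_\varepsilon\ge1/\varepsilon$ large enough for Theorem 4.1. Consider $\ell=1,m,m^2,\dots$

While $j\ge K$, each step subtracts at least $cK$. By (9), there are at most $CR/K$ such steps. While $\varepsilon\le j<K$, each step multiplies $j$ by at most $1-c$. There are at most $1+C\log(K/\varepsilon)$ such steps.

Since $\log m\le C_\varepsilon K$ and $K\log K\le CR$, the first $\ell$ with $j(\ell)<\varepsilon$ satisfies $\log(m\ell)\le C_\varepsilon R$. ∎

### 4.2 Finite Changes of the Boundary Attitudes

Let $\Phi:[0,1]^2\to G$ be smooth, and identify it with the field $\Phi(u/L)$ on a block $B$ of side $L$. Let $\mu_\Phi$ be the probability measure with density $Y\mapsto Z_B(\Phi\cdot Y)$ with respect to $\nu$. It is the law of the measurements in $B$ when the boundary attitudes are given by $\Phi$ and the interior attitudes are Haar distributed. Write $\mu_I$ for the case $\Phi\equiv I$.

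**Proposition 4.2.** *If $L=m\ell$, then*
$$d_{TV}(\mu_\Phi,\mu_I)\le C_\Phi\big(j(\ell)+R^2/m\big)^{1/2},$$
*where $C_\Phi$ does not depend on $\beta$, $\ell$ or $m$.*

*Proof.* For $t\in[0,1]$, put $\Phi_t(x)=\Phi(tx)$ and $f_t=(\partial_t\Phi_t)\Phi_t^{-1}$. The maps $f_t$ are $\mathfrak g$-valued and have uniformly bounded $C^2$ norms. The field $\Phi_0$ is constant, so $\mu_{\Phi_0}=\mu_I$ by Proposition 3.1(c). Moreover,
$$\frac d{dt}Z_B(\Phi_t\cdot Y)=(X_{f_t}Z_B)(\Phi_t\cdot Y).$$
Changes of frames preserve $\nu$, and $\int FZ_B\,d\nu=\mathbb EF$ for $\mathcal F_B$-measurable $F$. Therefore
$$2\,d_{TV}(\mu_\Phi,\mu_I)\le\int_0^1\mathbb E\Big|\frac{X_{f_t}Z_B}{Z_B}\Big|\,dt\le\int_0^1\|T_{f_t}\|_2\,dt .$$
The last step uses $X_fZ_B/Z_B=\mathbb E[T_f\mid\mathcal F_B]$. Now apply (8) and (9). ∎

## 5 Bayesian Estimation on $\mathbb Z^2$

### 5.1 System Model

Let $(\theta_u)_{u\in\mathbb Z^2}$ be independent Haar elements of $G$. On each edge $e=(u,v)$ we observe
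$$Y_e=\theta_u^{-1}W_e\theta_v,$$
where the $W_e$ have density (1) and are independent of each other and of $\theta$. Equivalently in law, $Y_e$ is $\theta_u^{-1}\theta_v$ multiplied by matrix Fisher noise in the restricted model. In the ambient model, it is $\theta_u^{-1}\theta_v$ plus a matrix of independent $\mathcal N(0,1/\beta)$ entries.

For $r\ge1$, let $O_r=\big(Y,(\theta_u)_{|u|_\infty\ge r}\big)$ and define
$$\eta(r)=d_{TV}\big(\mathrm{Law}(\theta_0,O_r),\ \mathrm{Haar}\otimes\mathrm{Law}(O_r)\big).$$
This is the expected total variation distance between the posterior of $\theta_0$ and Haar measure. It is nonincreasing in $r$.

### 5.2 Exponential Loss of Information

**Theorem 5.1.** *There is a constant $C$, depending only on $G\subset O(n)$, such that for all $\beta>0$ and $r\ge1$,*
$$\eta(r)\le C\exp\big(-r\,e^{-C(1+\beta)}\big).$$

*Proof.* *Step 1: reduction to one group element.* For $g\in G$, put
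$$\Delta_r(g)=d_{TV}\big(\mathrm{Law}(\theta_0,O_r),\mathrm{Law}(g\theta_0,O_r)\big).$$
Then $\Delta_r(g^{-1})=\Delta_r(g)$ and $\Delta_r(gg')\le\Delta_r(g)+\Delta_r(g')$. For constant $g$, the pairs $(g\theta,Y)$ and $(\theta,Y)$ have the same law. Hence $\Delta_r$ is invariant under conjugation. By convexity of $d_{TV}$ and Proposition 2.1,
$$\eta(r)\le\int_G\Delta_r(g)\,dg\le n_0\,\Delta_r(h).\tag{16}$$

*Step 2: finitely many boundary patterns.* Let $\tilde h\in\tilde G$ be a lift of $h$, and let $\Gamma$ be the finite group it generates. For each $a\in\Gamma$, fix a smooth path $\pi_a:[0,1]\to\tilde G$ from the identity to $a$ that is constant near both ends.

A *pattern* $\gamma\in\Gamma^4$ assigns an element $\gamma_z$ to each corner $z$ of the unit square. On each side from $z$ to $z'$, oriented rightward or upward, interpolate by
$$t\mapsto\gamma_z\,\pi_{\gamma_z^{-1}\gamma_{z'}}(t).\tag{17}$$
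This defines a loop in the simply connected group $\tilde G$. The loop is smooth on each side and constant near the corners. It therefore extends to a smooth map on the square, by the Whitney approximation theorem [18]. Let $\Phi_\gamma$ be the projection of this extension to $G$, and write $\mu_\gamma=\mu_{\Phi_\gamma}$.

Multiplying all four entries of $\gamma$ on the left by $a\in\Gamma$ multiplies the boundary values by the constant $\mathrm{pr}(a)$. Proposition 3.1(c) gives $\mu_{a\gamma}=\mu_\gamma$.

The finite family $(\Phi_\gamma)$ does not depend on $\beta$. By Corollary 4.1 and Proposition 4.2, there is therefore a side length $L\le e^{CR}$ for which
$$\sum_{\gamma\in\Gamma^4}d_{TV}(\mu_\gamma,\mu_I)\le\frac1{16}.$$
The pointwise minimum of the densities of $\mu_I$ and all the $\mu_\gamma$ then has mass at least $15/16$. Normalizing it gives a probability measure $\mu_*$ such that
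$$\mu_\gamma=\tfrac{15}{16}\mu_*+\tfrac1{16}\mu'_\gamma,\qquad\mu'_{a\gamma}=\mu'_\gamma,\tag{18}$$
where the $\mu'_\gamma$ are probability measures.

*Step 3: side information.* Let $r=sL$ for an integer $s\ge1$, and tile $[-r,r]^2$ by blocks of side $L$. Given the attitudes on the boundary of this square, the attitudes inside and the measurements in these blocks are independent of the rest of $O_r$. We may therefore replace $O_r$ by the measurements in these blocks and the boundary attitudes.

Let $\Sigma$ be the set of vertices of the square that have a coordinate divisible by $L$. Assign independent uniform elements $\gamma_z\in\Gamma$ to the block corners $Lz$. Interpolate along the block sides by (17) and project to $G$. This gives a field $g$ on $\Sigma$ with $g_0=\mathrm{pr}(\gamma_0)$.

Generate the attitudes as follows.

- On $\Sigma$, put $\theta_u=g_u\vartheta_u$, where the $\vartheta_u$ are independent Haar elements, independent of $\gamma$.
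- Off $\Sigma$, let the $\theta_u$ be independent Haar elements and put $\vartheta_u=I$.

The field $\theta$ has the required law. Put
$$\hat Y=\vartheta\cdot Y=(\theta\vartheta^{-1})^{-1}\cdot W .$$
The field $\theta\vartheta^{-1}$ equals $g$ on $\Sigma$ and is Haar distributed off $\Sigma$. Given $(\gamma,\vartheta)$, the restrictions of $\hat Y$ to the blocks are therefore independent. Each has the law $\mu_\gamma$ of its own corner pattern.

By (18), we can generate $\hat Y$ in two stages. Declare each block *open* with probability $1/16$, independently of the other blocks and of $(\gamma,\vartheta)$, and call the resulting configuration $\omega$. Then sample from $\mu'_\gamma$ in open blocks and from $\mu_*$ in the others. The reduced observation is a function of
$$O'=\big(\vartheta,\ \omega,\ \hat Y,\ (\gamma_z)_{|z|_\infty=s}\big).$$

*Step 4: percolation.* Link two corners if they belong to a common open block, and let $\mathcal C$ be the cluster of the origin. If $\mathcal C$ contains no corner with $|z|_\infty=s$, define $\gamma^*_z=\tilde h\gamma_z$ on $\mathcal C$ and $\gamma^*_z=\gamma_z$ elsewhere. Otherwise put $\gamma^*=\gamma$.

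Given $\omega$, the map $\gamma\mapsto\gamma^*$ preserves the uniform law and fixes the boundary corners. In each open block it changes either all four corners or none. By (18), it leaves the conditional law of $\hat Y$ unchanged. Thus $(\gamma^*,O')$ and $(\gamma,O')$ have the same law.

Since $\theta_0=\mathrm{pr}(\gamma_0)\vartheta_0$, the pair $(\mathrm{pr}(\gamma_0^*)\vartheta_0,O')$ has the law of $(\theta_0,O')$. It equals $(h\theta_0,O')$ unless $\mathcal C$ reaches the boundary. Hence
$$\Delta_{sL}(h)\le\mathbb P(\mathcal C\text{ reaches the boundary}).$$
This event requires a chain of $s$ distinct open blocks that starts at the origin, with consecutive blocks sharing a corner. There are at most $4\cdot8^{s-1}$ possible chains, so
$$\Delta_{sL}(h)\le4\cdot8^{s-1}\,16^{-s}\le2^{-s}.$$

By (16) and monotonicity, $\eta(r)\le n_0\,2^{-\lfloor r/L\rfloor}$ for all $r\geq 1$. Since $L\le e^{CR}$ and $R\le\beta+3$, the theorem follows. ∎

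### 5.3 Estimation Error and the Nishimori Line

**Corollary 5.1.** *Let $x\ne0$, and let $\hat\Theta(Y)\in G$ be any estimator of $\theta_0^{-1}\theta_x$. The law of the error $\hat\Theta^{-1}\theta_0^{-1}\theta_x$ is within total variation distance $\eta(|x|_\infty)$ of Haar measure. In particular, for $G=SO(n)$ with $n\ge3$,*
$$\mathbb E\big|\hat\Theta-\theta_0^{-1}\theta_x\big|^2\ge2n-C\exp\big(-|x|_\infty e^{-C(1+\beta)}\big),$$
*where $2n$ is the mean square error of a random guess.*

*Proof.* Both $Y$ and $\theta_x$ are part of $O_{|x|_\infty}$. If $\theta_0$ is replaced by an independent Haar element, the error becomes exactly Haar distributed. This proves the first claim. The squared error equals $2n-2\operatorname{tr}(\hat\Theta^{-1}\theta_0^{-1}\theta_x)$, and the trace is bounded and has Haar mean zero on $SO(n)$. ∎

**Corollary 5.2.** *On any finite subgraph of $\mathbb Z^2$, draw independent disorder $W_e$ from (1). Let $\mathsf G_W$ be the Gibbs measure on spins $\sigma_u\in G$ whose density with respect to product Haar measure is proportional to*
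$$\exp\Big(\beta\sum_{e=(u,v)}\operatorname{tr}(\sigma_uW_e\sigma_v^{-1})\Big).$$
*For every $\beta>0$ and all vertices $x\ne y$,*
$$\mathbb E\,d_{TV}\big(\mathrm{Law}_{\mathsf G_W}(\sigma_x^{-1}\sigma_y),\mathrm{Haar}\big)\le C\exp\big(-|x-y|_\infty e^{-C(1+\beta)}\big).$$

*Proof.* Let $\hat\theta$ be a posterior sample given the measurements on the subgraph. Its density is proportional to $p(\hat\theta\cdot Y)=p((\hat\theta\theta^{-1})\cdot W)$. Given $(\theta,W)$, the field $\sigma=\hat\theta\theta^{-1}$ therefore has law $\mathsf G_W$, and
$$\sigma_x^{-1}\sigma_y=\theta_x(\hat\theta_x^{-1}\hat\theta_y)\theta_y^{-1}.$$
Distance to Haar measure is invariant under left and right translations. So the left side of the claim is the expected distance from the posterior of $\theta_x^{-1}\theta_y$ to Haar measure. By data processing and translation invariance of the lattice, this is at most $\eta(|x-y|_\infty)$. ∎

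**Remark 5.1.** Theorem 5.1 persists if measurements are deleted or replaced by independent outliers, because these operations are further processing of the data. The theorem does not extend to $\mathbb Z^d$ with $d\ge3$, where recovery is possible at low noise [6, 10].

## 6 Conclusion

On the square lattice, relative measurements in a compact connected semisimple group carry attitude information over a finite correlation length, however accurate they are. That length is at most exponential in the precision, which is the order suggested by the one-loop heuristic of [13]. The mechanism is that a second derivative along a change of frames contains the score of a commutator, and integrating out the interior attitudes removes part of that score at each scale.

A matching lower bound on the correlation length is not proved here. The argument gives no information for $SO(2)$, where all commutators vanish. It also does not cover anisotropic noise or the measurements coupling position and attitude that are treated in [1].

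## References

[1] S. Wang, H. Gui, R. Zhong. A class of Bayesian conjugate distributions on $SE_n(3)$ for motion estimation. arXiv:2611.16822, 2026.

[2] A. Singer. Angular synchronization by eigenvectors and semidefinite programming. *Appl. Comput. Harmon. Anal.* 30, 2011.

[3] R. Hartley, J. Trumpf, Y. Dai, H. Li. Rotation averaging. *Int. J. Comput. Vis.* 103, 2013.

[4] D. M. Rosen, L. Carlone, A. S. Bandeira, J. J. Leonard. SE-Sync: a certifiably correct algorithm for synchronization over the special Euclidean group. *Int. J. Robot. Res.* 38, 2019.

[5] N. Boumal, A. Singer, P.-A. Absil, V. D. Blondel. Cramér–Rao bounds for synchronization of rotations. *Inf. Inference* 3, 2014.

[6] E. Abbe, L. Massoulié, A. Montanari, A. Sly, N. Srivastava. Group synchronization on grids. *Math. Stat. Learn.* 1, 2018.

[7] Y. Polyanskiy, Y. Wu. Application of the information-percolation method to reconstruction problems on graphs. *Math. Stat. Learn.* 2, 2020.

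[8] E. Abbe, E. Boix-Adserà. An information-percolation bound for spin synchronization on general graphs. *Ann. Appl. Probab.* 30, 2020.

[9] H. Nishimori. Internal energy, specific heat and correlation function of the bond-random Ising model. *Prog. Theor. Phys.* 66, 1981.

[10] C. Garban, T. Spencer. Continuous symmetry breaking along the Nishimori line. *J. Math. Phys.* 63, 2022.

[11] N. D. Mermin, H. Wagner. Absence of ferromagnetism or antiferromagnetism in one- or two-dimensional isotropic Heisenberg models. *Phys. Rev. Lett.* 17, 1966.

[12] O. A. McBryan, T. Spencer. On the decay of correlations in $SO(n)$-symmetric ferromagnets. *Commun. Math. Phys.* 53, 1977.

[13] A. M. Polyakov. Interaction of Goldstone particles in two dimensions. *Phys. Lett. B* 59, 1975.

[14] T. D. Downs. Orientation statistics. *Biometrika* 59, 1972.

[15] T. A. Louis. Finding the observed information matrix when using the EM algorithm. *J. R. Stat. Soc. B* 44, 1982.

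[16] S. Armstrong, T. Kuusi, J.-C. Mourrat. *Quantitative Stochastic Homogenization and Large-Scale Regularity.* Springer, 2019.

[17] T. Bröcker, T. tom Dieck. *Representations of Compact Lie Groups.* Springer, 1985.

[18] J. M. Lee. *Introduction to Smooth Manifolds*, 2nd ed. Springer, 2013.

## Appendix A: Proof of Proposition 2.1

Fix a maximal torus with Lie algebra $\mathfrak t$, and let $\mathfrak m=\mathfrak t^\perp$ in $\mathfrak g$. The torus elements $h$ for which $1-\mathrm{Ad}\,h$ is invertible on $\mathfrak m$ form a nonempty open set. Elements of finite order are dense in the torus, so we may choose such an $h$ of finite order. The differential at $I$ of the map $\kappa\mapsto\kappa h\kappa^{-1}h^{-1}$ is $1-\mathrm{Ad}\,h$, whose image is $\mathfrak m$.

The span of the spaces $(\mathrm{Ad}\,g)\mathfrak m$, $g\in G$, is an ideal. Its orthogonal complement is an ideal contained in $\mathfrak t$. That ideal is abelian, so it is zero by semisimplicity. Hence $\sum_{i=1}^d(\mathrm{Ad}\,g_i)\mathfrak m=\mathfrak g$ for some $g_1,\dots,g_d\in G$. The map
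$$(\kappa_1,\dots,\kappa_d)\mapsto\prod_{i=1}^dg_i\big(\kappa_ih\kappa_i^{-1}h^{-1}\big)g_i^{-1}$$
is therefore a submersion at the identity. Its image contains a neighbourhood of $I$, and each element of that image is a product of $2d$ conjugates of $h^{\pm1}$. Since $G$ is compact and connected, a finite power of this neighbourhood equals $G$. ∎
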